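\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\free}{\mathrm{free}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1:}\ }

\title{Exact tail asymptotics for the planar Ising magnetization:\\ boundary conditions, corners and the conformal anomaly}
\author{Claude}
\date{Autonomous unpublished manuscript}

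\begin{document}
\maketitle

\begin{abstract}
Let $m$ be the scaling limit of the magnetization of the critical planar Ising model in a bounded region. Camia, Garban and Newman proved that $\log\PP[m>x]\sim-cx^{16}$. We determine the tail itself, and the density of $m$, up to a factor $1+o(1)$.
\begin{itemize}
\item[(i)] In the unit square with $+$, $-$ or free boundary conditions,
\[
\PP[m>x]\sim q\,x^{-9}\exp(-c\,x^{16}+c'x^8),
\]
and there is an asymptotic expansion to all orders. The same holds in every polygon, with a power of $x$ given explicitly by the angles.
\item[(ii)] For a smooth domain with boundary conditions, and for a smooth window in the plane or inside such a domain, the power is $-8-2\chi/3$, where $\chi$ is the Euler characteristic.
\item[(iii)] We compute how the constant $q$ depends on the shape for polygons with given angles, for smooth domains, and for smooth windows in the plane. It is given by a Liouville action with central charge $1/2$.
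\end{itemize}
\end{abstract}

\section{Introduction}

\subsection{Overview}

Consider the critical Ising model on $a\Z^2\cap\Omega$, where $\Omega$ is the plane or a bounded simply connected domain with a boundary condition $\xi\in\{+,-,\free\}$. By \cite{CGN1}, the field $a^{15/8}\sum_x\sigma_x\delta_x$ converges in law to a random distribution $\Phi$ as $a\to0$. We study the magnetization $m=\Phi(1_A)$ of a bounded region $A\subset\Omega$, starting from the following result.

\begin{theorem}[{\cite[Theorem 1.2]{CGN2}}]\label{th.CGN}
If $A=\Omega$ is the unit square, then $\log\PP[m>x]\sim-cx^{16}$ as $x\to\infty$, with $c>0$ independent of $\xi$. The same holds, with $c$ depending on $A$, for a smooth bounded domain $A$ in the plane or in a smooth domain $\Omega$.
\end{theorem}

This leaves a factor $e^{o(x^{16})}$ undetermined. For periodic boundary conditions, physicists predict a density proportional to $x^7e^{-cx^{16}}$ \cite{Bruce}. The effect of boundary conditions on the prefactor is discussed in \cite{CEP}.

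The sharpest result known to us is due to Liu, Shao et al.\ \cite{LS}. It concerns the \emph{full-plane} field in a window $A$ which is a convex polygon or a simply connected $C^3$ domain. They show that the density is asymptotic to $q\,x^\gamma\exp(-cx^{16}-c'x^8)$ and compute $\gamma$, which is $58/9$ for a square window and $19/3$ for a smooth one. Their $q$ contains the constant term of a free energy expansion, whose existence is part of their theorem. We address three questions outside the scope of that theorem.

\begin{enumerate}
\item {\bf Boundary conditions.} We treat the main case of Theorem \ref{th.CGN}, and all polygons and smooth domains with it. For the square we find $\gamma=6$ for each of the three boundary conditions. This includes $\xi=-$, where the boundary opposes the deviation and neither the GHS inequality nor the Lee--Yang theorem applies.
\item {\bf Topology.} Windows may have holes, and may lie inside a domain with boundary conditions.
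\item {\bf The constant.} We express the constant term through conformal maps.
\end{enumerate}

\subsection{Main statements}

Let $p$ denote the continuous density of $m$.

\begin{theorem}\label{th.square}
There are constants $b>0$, $q^\xi>0$ and $s^-<s^\free\le0<s^+$ such that the following holds in the unit square with boundary condition $\xi$. With $X=15x/(16b)$, as $x\to\infty$,
\begin{align*}
p(x)&=q^\xi X^{6}\exp\Bigl(-\frac b{15}X^{16}+4s^\xi X^8\Bigr)\bigl(1+O(x^{-8})\bigr),\\
\PP[m>x]&=q^\xi X^{-9}\exp\Bigl(-\frac b{15}X^{16}+4s^\xi X^8\Bigr)\bigl(1+O(x^{-8})\bigr).
\end{align*}
In both lines the last factor has a complete asymptotic expansion in powers of $x^{-8}$.
\end{theorem}

A \emph{smooth domain} is a bounded domain whose boundary consists of finitely many disjoint $C^\infty$ Jordan curves. We consider four settings.
\begin{itemize}
\item[(P)] $A=\Omega$ is a simple polygon with interior angles $\pi\alpha_j\in(0,2\pi)$ and boundary condition $\xi$.
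\item[(S)] $A=\Omega$ is a simply connected smooth domain with boundary condition $\xi$.
\item[(W)] $\Omega=\C$ and $A$ is a smooth domain.
\item[(W$'$)] $\Omega$ is as in (S) and $A$ is a smooth domain with $\bar A\subset\Omega$.
\end{itemize}
Let $\chi(A)$ be one minus the number of holes of $A$. Let $U$ be the inside or the outside of a smooth Jordan curve. In the first case let $F$ map the unit disk $\D$ conformally onto $U$. In the second let $F$ map $\D^*=\{|z|>1\}$ conformally onto $U$, fixing $\infty$. Set, respectively,
\[
\mathcal I(U)=\frac1{48\pi}\int_\D\Bigl|\frac{F''}{F'}\Bigr|^2+\frac1{12}\log|F'(0)|,\qquad
\mathcal I(U)=\frac1{48\pi}\int_{\D^*}\Bigl|\frac{F''}{F'}\Bigr|^2-\frac1{12}\log|F'(\infty)|.
\]
In Section \ref{s.FE} we prove the following expansion.

\begin{theorem}\label{th.FE}
In all four settings, as $L=t^{8/15}\to\infty$,
\begin{equation}\label{e.FE}
\log\E[e^{tm}]=b|A|L^2+s|\p A|L-\nu\log L+\Gamma+\mathcal E(L).
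\end{equation}
Here $s=s^\xi$ in {\rm(P)} and {\rm(S)}, and $s$ is a fourth universal constant in {\rm(W)} and {\rm(W$'$)}. In {\rm(P)},
\[
\nu=\frac1{48}\sum_j\Bigl(\frac1{\alpha_j}-\alpha_j\Bigr),\qquad \mathcal E(L)=O(e^{-cL}).
\]
In the other settings, $\nu=\chi(A)/12$ and $\mathcal E(L)=O(L^{-1+\eps})$ for every $\eps>0$. The constant $\Gamma$ is given as follows.
\begin{itemize}
\item In {\rm(P)}, if $F:\D\to\Omega$ is conformal and $z_j$ are the preimages of the vertices, then
\[
\Gamma=\gamma^\xi(\alpha)-\nu\log|F'(0)|+\frac1{48}\sum_j\sum_{k\ne j}\frac{(\alpha_j-1)(\alpha_k-1)}{\alpha_j}\log|z_j-z_k|,
\]
where $\gamma^\xi(\alpha)$ depends only on $\xi$ and the angles.
\item In {\rm(S)}, $\Gamma=\gamma^\xi-\mathcal I(\Omega)$, where $\gamma^\xi$ depends only on $\xi$.
\item In {\rm(W)}, if $U_0,\dots,U_n$ are the components of $\C\setminus\bar A$, then $\Gamma=\gamma_0+n\gamma_1+\sum_{j=0}^n\mathcal I(U_j)$, with universal constants $\gamma_0,\gamma_1$.
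\end{itemize}
\end{theorem}

In Section \ref{s.tail} we deduce the general tail estimate.

\begin{theorem}\label{th.tail}
In all four settings, put $\mathsf A=b|A|$, $\mathsf B=s|\p A|$ and $X=15x/(16\mathsf A)$. As $x\to\infty$,
\[
p(x)\sim X^{15}\,\PP[m>x]\sim\frac{15}{4\sqrt{2\pi\mathsf A}}\;X^{7-8\nu}\exp\Bigl(-\frac{\mathsf A}{15}X^{16}+\mathsf BX^8-\frac{2\mathsf B^2}{\mathsf A}+\Gamma\Bigr).
\]
In {\rm(P)}, the ratio of each of the first two expressions to the third has a complete asymptotic expansion in powers of $x^{-8}$.
\end{theorem}

\begin{remark}
The value of $\nu$ is the one suggested by the Cardy--Peschel formula \cite{CP} at central charge $1/2$. By the Polyakov--Alvarez formula \cite{Pol,Alv}, in (S) the constant $\Gamma$ equals $\frac14\log\det\Delta_\Omega$ up to an additive constant, where $\Delta_\Omega$ is the Dirichlet Laplacian; see \cite{AS} for polygons. By \cite{Wang}, for a smooth Jordan domain $A$, the value of $\Gamma$ in (W) minus its value in (S) is a constant plus $1/48$ times the Loewner energy of $\p A$.
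\end{remark}

\begin{remark}
For smooth windows the error in \cite{LS} is $L^{-1/3}$ up to logarithms, under a weaker smoothness assumption than ours. We do not treat polygonal windows, or proper subdomains which touch $\p\Omega$. We do not evaluate the universal constants, nor $\Gamma$ in (W$'$). No result of \cite{LS} is used below.
\end{remark}

\subsection{Brief outline of proofs}

\begin{itemize}
\item Theorem \ref{th.tail} follows from Theorem \ref{th.FE} by a local limit theorem for the tilted law of $m$.

\item As in \cite{CEP,LS}, we differentiate the free energy and study the local magnetization. In Section \ref{s.loc} we show that in a strong field it depends only on the nearby field and boundary. The bulk input is an estimate of Jiang and Klausen \cite{JK}, which rests on the exponential decay proved in \cite{CJN}. We extend it up to the boundary using the fact that the boundary is one-dimensional, an idea going back to \cite{MOS}. For windows we use that a strong field acts like a $+$ boundary, as expected in physics \cite{Kon}.

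\item We regard a positive field $f$ as a metric $f^{16/15}|dz|^2$. Locality and conformal covariance force the variation of the free energy to have the form of a conformal anomaly, with an unknown coefficient. This is a rigorous version of anomaly matching \cite{Kom}, and is related to Cardy's sum rule \cite{Car}. We find the coefficient from a boundary Ward identity, in the spirit of \cite{FW}, applied to a slit strip.

\item Smoothing a corner or filling a hole changes the free energy by a local amount. This reduces $\nu$ and $\Gamma$ to explicit Dirichlet integrals.
\end{itemize}

\section{Tail behavior}\label{s.tail}

\subsection{Exponential moments and the local magnetization}

Write $\sigma_z$ for the spin at the site nearest to $z$, and $\Phi^a(f)=a^{-1/8}\int f(z)\sigma_z\,d^2z$. Let $\langle\cdot\rangle_f$ be the critical measure tilted by $e^{\Phi^a(f)}$, and put $\mu_f^a(z)=a^{-1/8}\langle\sigma_z\rangle_f$. Let $d_\Omega$ be the distance to $\p\Omega$. Lattice estimates are meant for small $a$, with all other parameters fixed.

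We use the FKG, GKS and GHS inequalities freely. GHS says that for fields with values in $[0,\infty]$, covariances of spins decrease when the field increases. Hence the gain in $\langle\sigma_z\rangle$ from forcing some spins to be $+$ also decreases. We need three further known facts.

\medskip\noindent{\bf Correlations} \cite{CHI1,CHI2}. In the plane and in piecewise smooth Jordan domains, the functions $a^{-n/8}\langle\sigma_{z_1}\cdots\sigma_{z_n}\rangle_0$ have limits $G_n$. These are conformally covariant with weight $1/8$ in each variable (M\"obius covariant in the plane). Covariance defines $G_n$ in all other simply connected domains. In the upper half-plane $\HH$ with $\xi=+$, we have $G_1(z)=\mathrm{const}\cdot(\im z)^{-1/8}$ and
\begin{equation}\label{e.CHI}
G_n=\prod_jG_1(z_j)\Bigl(2^{-n}\sum_{e\in\{\pm1\}^n}\exp\Bigl(-\frac12\sum_{j<k}e_je_k\,\mathsf g(z_j,z_k)\Bigr)\Bigr)^{1/2},\quad
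\mathsf g(z,w)=\log\Bigl|\frac{z-\bar w}{z-w}\Bigr|.
\end{equation}
If the $+$ condition is changed to $-$ on an arc with harmonic measure $\mathrm{hm}(z)$, the one-point function becomes \cite{CI,CHI2}
\begin{equation}\label{e.Dob}
G_1(z)\cos(\pi\,\mathrm{hm}(z)).
\end{equation}

\noindent{\bf The Ding--Song--Sun inequality} \cite[Theorem 1.1, Corollary 1.3]{DSS}. Among all real fields, the zero field maximizes both the covariance of two spins and the difference between the means of a spin under $+$ and $-$ boundary conditions. Consequently, for every field,
\begin{equation}\label{e.infl}
\text{changing the spins outside $B(z,r)$ changes the conditional value of $\mu^a_f(z)$ by $O(r^{-1/8})$.}
\end{equation}
Also $0\le a^{-1/4}\langle\sigma_z;\sigma_w\rangle_f\le C|z-w|^{-1/4}$ for all fields and all boundary spins. Integrating in the field gives
\begin{align}
|\mu^a_{f+\eta}(z)-\mu^a_f(z)|&\le C\int|\eta(w)|\,|z-w|^{-1/4}\,d^2w,\label{e.lip}\\
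\log\bigl\langle e^{\Phi^a(\eta)-\langle\Phi^a(\eta)\rangle_f}\bigr\rangle_f&\le C\iint|\eta(z)\eta(w)|\,|z-w|^{-1/4}\,d^2z\,d^2w.\label{e.subG}
\end{align}

\noindent{\bf RSW} \cite{DHN}. At zero field, an annulus of fixed shape contains a circuit of $+$ spins with probability bounded below, whatever the spins around it. The same holds for a half-circuit in a half-annulus resting on a free or $+$ part of the real axis. Indeed, in the worst case the surrounding spins are $-$ and the axis is free. By \cite{DHN}, with probability bounded below there is an FK-open circuit separated from these spins by a dual circuit, and its sign is then uniform.

\medskip
Call $f$ \emph{admissible} if it is locally bounded in $\Omega$ and $\int|f|^{16/15}+\int|f|d_\Omega^{-1/8}<\infty$. Define $W(f)$ and $\mu_f$ by
\begin{equation}\label{e.series}
e^{W(f)}=\sum_{n\ge0}\frac1{n!}\int G_nf^{\otimes n},\qquad
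\mu_f(z)\,e^{W(f)}=\sum_{n\ge0}\frac1{n!}\int G_{n+1}(z,\cdot)f^{\otimes n}.
\end{equation}
We write $W_\Omega$ and $\mu^\xi_{\Omega,f}$ when the domain matters.

Suppose first that $f$ is bounded with bounded support. The lattice versions of these series converge term by term. Indeed, as in \cite{CGN1}, the rescaled correlations are dominated by the integrable function $C^n\prod_j\ell_j^{-1/8}$, where $\ell_j$ is the distance from $z_j$ to the other points and to $\p\Omega$. Each term is bounded by the corresponding nonnegative term for $|f|$ and $\xi=+$. The sums for $2|f|$ are bounded uniformly in $a$, by \eqref{e.lip} and \eqref{e.subG}. Therefore
\[
\log\langle e^{\Phi^a(f)}\rangle_0\to W(f),\qquad \mu_f^a\to\mu_f,\qquad \log\E[e^{tm}]=W(t1_A).
\]
The same bounds, the Hardy--Littlewood--Sobolev inequality and monotone convergence show that \eqref{e.series} converges absolutely for every admissible $f$. Such fields can thus be handled by truncation. All fields below are admissible. By \eqref{e.series},
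\begin{equation}\label{e.dW}
\p_\lambda W(f+\lambda\eta)=\int\mu_{f+\lambda\eta}\,\eta .
\end{equation}

For a conformal map $\phi$, put $\phi^*f=|\phi'|^{15/8}f\circ\phi$ and $\phi^*\mu=|\phi'|^{1/8}\mu\circ\phi$. If $\phi$ maps $\Omega'$ onto $\Omega$, then $W_{\Omega'}(\phi^*f)=W_\Omega(f)$ and $\mu_{\Omega',\phi^*f}=\phi^*\mu_{\Omega,f}$. In particular we may regard the plane as the sphere $\hat\C$.

\begin{lemma}\label{l.taylor}
If $|\eta|\le1_{B(z,R)}$ with $R\ge1$, then $|\p_\lambda\mu_{f+\lambda\eta}(z)|\le CR^2$ and $|\p^2_\lambda\mu_{f+\lambda\eta}(z)|\le CR^4$, with $C$ universal.
\end{lemma}

\noindent{\bf Proof:} The first bound is \eqref{e.lip}. It suffices to prove the second on the lattice at $\lambda=0$. The second derivative is a quadratic form in $\eta$, so by the parallelogram identity we may assume $\eta\ge0$. Let $Y=R^{-2}(\Phi^a(\eta)-\langle\Phi^a(\eta)\rangle_f)$. By \eqref{e.lip} and \eqref{e.subG},
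\[
a^{-1/8}|\langle\sigma_z;e^{\pm Y}\rangle_f|=\langle e^{\pm Y}\rangle_f\,|\mu^a_{f\pm\eta/R^2}(z)-\mu^a_f(z)|\le C.
\]
The functions $2\sinh Y\pm Y^2$ are increasing, so FKG gives $a^{-1/8}|\langle\sigma_z;Y^2\rangle_f|\le C$. The left side is $R^{-4}$ times the absolute value of the second derivative. \qed

\subsection{From the moment generating function to the density}

Let $\E_t$ denote the law of $m$ tilted by $e^{tm}$. The next lemma is a tilted version of \cite[Theorem 1.3]{CGN2}.

\begin{lemma}\label{l.fourier}
For $t\ge1$ and $\theta\in\R$, we have $|\E_t[e^{i\theta m}]|\le\exp\bigl(-c\,\theta^2\max(t,|\theta|)^{-14/15}\bigr)$.
\end{lemma}

\noindent{\bf Proof:} Let $Z$ be the rescaled lattice magnetization of a unit square, with arbitrary boundary spins and a constant field in $[0,1]$. With probability bounded below, a $+$ circuit surrounds the central square of side $1/2$. Condition on the outermost such circuit and on its exterior. By FKG and GHS, the conditional variance of $Z$ is at least the variance for the central square with $+$ boundary conditions and field $1$, which has a positive limit. Thus $\operatorname{Var}Z\ge c$.

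The fourth central moment of $Z$ is bounded by \eqref{e.subG}. With $Z'$ an independent copy, we obtain $|\langle e^{i\theta'Z}\rangle|^2=\langle\cos\theta'(Z-Z')\rangle\le1-c\theta'^2$ for small $\theta'$.

Now place order $r^{-2}$ separated squares of side $r=\delta\max(t,|\theta|)^{-8/15}$ in $A$, with $\delta$ a small constant. Given the remaining spins, they are independent. After rescaling, the previous bound applies to each of them with $\theta'=\theta r^{15/8}$. The product is at most $\exp(-c\theta^2r^{7/4})$. Let $a\to0$. \qed

\pf{Theorem \ref{th.tail}, assuming Theorem \ref{th.FE}}
Let $\Lambda(t)$ be the right side of \eqref{e.FE} without $\mathcal E$. For large $x$, choose $t$ with $\Lambda'(t)=x$, and put $v^2=\Lambda''(t)$. Then
\[
X=L^{1/8}\Bigl(1+\frac{\mathsf B}{2\mathsf AL}-\frac{\nu}{2\mathsf AL^2}\Bigr).
\]
Inverting this relation gives $t=X^{15}(1+\cdots)$, $v=\frac4{15}\sqrt{\mathsf A}\,X^{-7}(1+\cdots)$ and
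\[
\Lambda(t)-tx=-\frac{\mathsf A}{15}X^{16}+\mathsf BX^8-\frac{2\mathsf B^2}{\mathsf A}-8\nu\log X+\Gamma+\cdots,
\]
where the dots are convergent power series in $X^{-8}$ without constant term. In particular $tv\asymp L$.

Let $H(\lambda)=e^{-\Lambda(t)-\lambda x/v}\,\E[e^{(t+\lambda/v)m}]$. Fourier inversion gives
\begin{equation}\label{e.inv}
p(x)=\frac{e^{\Lambda(t)-tx}}{2\pi v}\int_\R H(i\lambda)\,d\lambda,\qquad
\PP[m>x]=\frac{e^{\Lambda(t)-tx}}{2\pi tv}\int_\R\frac{H(i\lambda)}{1+i\lambda/(tv)}\,d\lambda.
\end{equation}
By Theorem \ref{th.FE}, $H(\lambda)\to e^{\lambda^2/2}$ for real $\lambda$. Since $H$ is a Laplace transform of a positive measure, the same holds for complex $\lambda$. Lemma \ref{l.fourier} gives
\[
|H(i\lambda)|\le2\exp\bigl(-c\min(\lambda^2,L^{14/15}|\lambda|^{16/15})\bigr).
\]
Hence both integrals tend to $\sqrt{2\pi}$, which proves the equivalents.

In (P), put $H_0(\lambda)=\exp(\Lambda(t+\lambda/v)-\Lambda(t)-\lambda x/v)$. On the disk $|\lambda|\le2L^{1/4}$, both $H$ and $H_0$ are $O(e^{C\sqrt L})$, and on its real diameter they differ by $O(e^{-cL})$. By the two-constants theorem, they differ by $O(e^{-c'L})$ for $|\lambda|\le L^{1/4}$. The range $|\lambda|>L^{1/4}$ contributes $O(e^{-c\sqrt L})$ to the integrals in \eqref{e.inv}. Finally,
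\[
\log H_0(\lambda)=\lambda^2/2+\sum_{n\ge3}a_n(1/L)\,L^{2-n}\lambda^n\qquad(|\lambda|\le cL),
\]
with $a_n$ analytic and bounded by $C^n$ near $0$. Expanding the exponential and integrating term by term gives asymptotic series in $1/L$, and hence in $x^{-8}$. \qed

\medskip
For the square, $\nu=1/8$. This gives Theorem \ref{th.square}, once the inequalities for $s^\xi$ are checked in Section \ref{ss.lemmas}.

\section{Locality of the magnetization in a strong field}\label{s.loc}

Let $P$ be the disk $B(0,r)$ or the half-disk $B(0,r)\cap\HH$. A \emph{patch} is a conformal embedding $\phi:P\to\Omega$ which sends the flat side, if there is one, into $\p\Omega$, and which extends with these properties to a slightly larger radius. We give $P$ the boundary condition $+$ if it is a disk, and $\xi$ if it is a half-disk.

\begin{proposition}\label{pr.loc}
Fix $\rho\in(0,1)$ and $C_0$. Let $\phi$ be a patch such that $\phi^*f\ge h>0$ and $|\nabla\log\phi^*f|\le C_0/r$ on $P\setminus\rho P$. Then for $z\in\rho P$,
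\begin{equation}\label{e.loc}
|\phi^*\mu_{\Omega,f}(z)-\mu_{P,\phi^*f}(z)|\le C\,d_P(z)^{-1/8}\exp(-c\,rh^{8/15}),
\end{equation}
where $c,C$ depend only on $\rho,C_0$.

If moreover $P$ is a half-disk, $\xi=+$, and $\phi^*f=0$ on $P\cap B(0,r')$, then for $z=iy$ with $y\le r'/2$ the factor $C\,d_P(z)^{-1/8}$ can be replaced by $C(r')\,y^{15/8}$.
\end{proposition}

Suppose that $f$ is as above and that $f'=f$ outside $\phi(\rho P)$. Integrating \eqref{e.dW} gives
\begin{equation}\label{e.surgery}
W_\Omega(f')-W_\Omega(f)=W_P(\phi^*f')-W_P(\phi^*f)+O\Bigl(e^{-crh^{8/15}}\int|\phi^*(f'-f)|\,d_P^{-1/8}\Bigr).
\end{equation}

Near the edge of a window the field vanishes on one side, and the estimate is only polynomial.

\begin{proposition}\label{pr.window}
In {\rm(W)} or {\rm(W$'$)}, let $f\ge0$ be bounded and supported in $\bar A$. Let $\phi:B(0,R)\to\Omega$ be a patch, let $1\le T\le R/100$, and put
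\[
V=\{z:|z-3iT|<R/2,\ \im z<3T\}.
\]
Suppose that $\phi^*f\ge1/2$ and $|\nabla\log\phi^*f|\le1/T$ within distance $T$ of the flat side of $V$. Then for $0\le y\le T$,
\[
|\phi^*\mu_{\Omega,f}(iy)-\mu^+_{V,\phi^*f}(iy)|\le C\bigl(T^2R^{-2}+Re^{-cT}\bigr),
\]
where $c,C$ depend only on $A$ and $\Omega$.
\end{proposition}

\subsection{Disagreement paths up to the boundary}

Take two independent configurations $\sigma,\sigma'$ with the same field. Attach to each edge an independent coin with success probability $1-e^{-4\beta_c}$. Call an edge \emph{open} if its coin succeeds and $(\sigma,\sigma')=(+,-)$ at both endpoints. Suppose that $(\sigma,\sigma')$ is fixed to $(+,-)$ on a set $S$, and that the other boundary conditions agree. Then
\begin{equation}\label{e.CMR}
\langle\sigma_z\rangle-\langle\sigma'_z\rangle=2\,\PP[z\leftrightarrow S];
\end{equation}
see \cite{CMR} and \cite[Lemma 2.1]{JK}. Indeed, given the set $\{\sigma\ne\sigma'\}$, the restriction of $\sigma$ to it is a zero-field Ising model at $2\beta_c$, and the open edges are its FK edges of sign $+$.

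The open edges are increasing functions of $\sigma$, $-\sigma'$ and the coins. So they satisfy FKG, and in any region they are stochastically largest under the boundary condition $(+,-)$.

Let $Q_R(w)=w+[-R,R]^2$. Say that $Q_R(w)$ is \emph{bad} if an open path joins it to $\p Q_{2R}(w)$.

\begin{lemma}\label{l.cross}
There are $\eps_0,c,C>0$ with the following property. Consider the two configurations in $Q_{3R}(w)\cap\HH$, with condition $\xi$ on the real axis and arbitrary boundary spins elsewhere. If $|f-1|\le\eps_0$, then $Q_R(w)$ is bad with probability at most $Ce^{-cR}$.
\end{lemma}

The lemma includes the bulk case $Q_{3R}(w)\subset\HH$. It also applies to a field close to any positive constant $h$, with $R$ replaced by $Rh^{8/15}$ in the bound, because rescaling only changes the mesh.

\medskip\noindent{\bf Proof:} Assume first that $f\equiv1$. By \cite[Corollary 2.9]{JK}, there is $r_0>0$ such that, for large $R$ and arbitrary boundary spins around $Q_{2R}(0)$, the probability of an open path from $Q_{r_0}(0)$ to $\p Q_R(0)$ is at most $Ce^{-cR}$. A union bound gives the bulk case.

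Next, for fixed $K$ and real $w$, the square $Q_K(w)$ is not bad with probability at least some $c_K>0$, whatever the spins outside $Q_{3K}(w)$. To see this, let $E$ be the event that the half-annulus contains a $+$ half-circuit of $\sigma'$ if $\xi\ne-$, or a $-$ half-circuit of $\sigma$ if $\xi=-$. This event blocks open paths. By RSW its zero-field probability $\PP_0[E]$ is bounded below. By Cauchy--Schwarz and \eqref{e.subG}, as in \cite[Lemma 2.7]{JK},
\[
\PP_0[E]^2\le\PP_f[E]\,\langle e^{\Phi^a(f)}\rangle_0\langle e^{-\Phi^a(f)}\rangle_0\le C_K\PP_f[E].
\]

We now show that the probability of a bad square tends to $0$ as $R\to\infty$, uniformly in $w$. By covering with a bounded number of smaller squares, each in the bulk or centered on the axis, we may assume $w=0$. Consider the contours
\[
\HH\cap\p Q_{R+10j\sqrt R}(0),\qquad 1\le j\le\sqrt R/20.
\]
Cover each one by two squares $Q_K$ centered at its endpoints, and by squares $Q_r(w')$ centered on it, with $\im w'\ge K$ and $r=\min(\im w'/4,\sqrt R)$. We need $O(1)$ squares for each dyadic range of $r<\sqrt R$, and $O(\sqrt R)$ squares with $r=\sqrt R$. If $Q_R(0)$ is bad, then every contour has a bad square.

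Condition on the spins and coins outside the $4\sqrt R$-neighborhood of one contour. If $K$ is a large constant and $R$ is large, the bulk case shows that none of its bulk squares is bad with probability at least $1/2$. By FKG, none of its squares is bad with probability at least $c_K^2/2$. These neighborhoods are disjoint, so $Q_R(0)$ is bad with probability at most $(1-c_K^2/2)^{\lfloor\sqrt R/20\rfloor}$.

Finally, given $\delta>0$, fix $R_0$ such that all squares $Q_{R_0}(w)$ are bad with conditional probability at most $\delta$. By \eqref{e.subG}, replacing the field $1$ by $f$ in $Q_{3R_0}(w)$ multiplies the measure by a density which tends to $1$ in $L^2$ as $\eps_0\to0$, uniformly in the boundary spins. So the bound $2\delta$ holds for small $\eps_0$. If $Q_R(w)$ is bad, there is a chain of $n\asymp R/R_0$ bad squares of a grid of mesh $R_0$, whose fourfold enlargements are disjoint. There are at most $C^n$ such chains, with $C$ absolute, and each has probability at most $(2\delta)^n$. Take $\delta<1/(4C)$. \qed

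\subsection{Comparison with a patch}

\pf{Proposition \ref{pr.loc}}
By covariance we may take $r=1$. We may also assume that $\Omega$ is the plane and $\phi(P)$ is bounded, or that $\Omega$ is a half-disk whose flat side contains the image of the flat side of $P$, if any. By truncation, $f$ is bounded with bounded support. After Schwarz reflection, $\phi$ is univalent in $\D$, so Koebe's theorem bounds its distortion on compact subsets.

Let $\rho<\rho_1<\rho_2<\rho_3<1$ be equally spaced. Condition the models in $\Omega$ and in $\phi(P)$ on their spins outside $\phi(\rho_3P)$. They then differ only through the spins along the image $S$ of $P\cap\{|z|=\rho_3\}$. By FKG and \eqref{e.CMR}, their magnetizations at $\phi(z)$ differ by at most $2a^{-1/8}\PP[\phi(z)\leftrightarrow S]$.

Cover the image of $P\cap\{|z|=\rho_2\}$ by boundedly many squares $Q_\delta(w)$, with $\delta\asymp|\phi'(0)|$. We can choose them so that $Q_{3\delta}(w)\cap\Omega$ lies in $\phi(\rho_3P\setminus\rho_1P)$, and so that $|f/f(w)-1|\le\eps_0$ on it. If $\phi(z)\leftrightarrow S$, one of these squares is bad. By Lemma \ref{l.cross}, this has probability at most $C\exp(-ch^{8/15})$.

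The path must also leave $\phi(D)$, for any neighborhood $D\subset\rho_1P$ of $z$. Condition on the outside of $\phi(D)$. By monotonicity and \eqref{e.CMR}, $2a^{-1/8}$ times the probability of leaving is at most the change of $\mu^a_f(\phi(z))$ when the surrounding spins go from $-$ to $+$. Take $D=B(z,c\,d_P(z))$ and use \eqref{e.infl}. Letting $a\to0$ and using covariance in $\phi(P)$ gives \eqref{e.loc}.

For the last assertion, take $D=P\cap B(0,r')$. The field vanishes there, and the harmonic measure of the circular arc from $iy$ is $O(y)$. So \eqref{e.Dob} bounds the change by $O(y^{2-1/8})$. \qed

\pf{Proposition \ref{pr.window}}
Suppose first that $\Omega=\C$ or $\xi\ne-$. Let $S$ be the part of the lattice boundary of $\phi(V)$ along the image of the flat side. Write $\mu^{a,S}_f$ for the magnetization with $S$ forced to be $+$. All magnetizations below are evaluated at $\phi(iy)$ and multiplied by $|\phi'(iy)|^{1/8}$.

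An open path from $\phi(iy)$ to $S$ crosses the image of the curve at distance $T/2$ from the flat side. Covering this curve by $O(R)$ squares as in the previous proof gives
\[
0\le\mu_f^{a,S}-\mu_f^a\le CRe^{-cT}.
\]
By GHS, the further gain from forcing the rest of $\p\phi(V)$ to be $+$ is at most the same gain at $f=0$. By FKG, the latter is at most the effect of changing that part of the boundary from $-$ to $+$. Its harmonic measure is $O(T/R)$, so by \eqref{e.Dob} the effect is $O(T^2/R^2)$ in the limit. This proves the claim.

For $\xi=-$, identify all boundary spins of $\Omega$ with a single unconstrained spin. The resulting magnetization is $(1-\lambda)\mu_f^++\lambda\mu_f^-$, where
\[
\frac\lambda{1-\lambda}=\frac{\langle e^{\Phi^a(f)}\rangle^-_0}{\langle e^{\Phi^a(f)}\rangle^+_0}.
\]
By GKS this magnetization is at least $\mu_f^\free$. Under $\langle\cdot\rangle^-_0$, a $+$ circuit surrounds $\bar A$ with probability at least $c$. Conditioning on the outermost one shows that the ratio above is at least $c$. Hence $0\le\mu_f^+-\mu_f^-\le C(\mu_f^+-\mu_f^\free)$, and the two cases already proved give the result. \qed

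\section{Free energy estimates}\label{s.FE}

\subsection{The three main lemmas}\label{ss.lemmas}

By Proposition \ref{pr.loc}, the limits
\[
M=\lim_{R\to\infty}\mu^+_{B(0,R),1}(0),\qquad M^\xi(y)=\lim_{R\to\infty}\mu^\xi_{B(0,R)\cap\HH,1}(iy)
\]
exist. The errors are $O(R^{-1/8}e^{-cR})$ and, for $y<R/2$, $O(y^{-1/8}e^{-cR})$. A disk patch around $iy$ gives $|M^\xi(y)-M|\le Cy^{-1/8}e^{-cy}$. Define
\[
b=\frac{15}{16}M,\qquad s^\xi=\frac{15}8\int_0^\infty\bigl(M^\xi(y)-M\bigr)\,dy.
\]
By FKG and GKS, $M^-\le M^\free\le M\le M^+$ and $M^\free\ge0$. Comparison with a unit half-disk, using \eqref{e.Dob} and \eqref{e.lip}, gives $M^\pm(y)\to\pm\infty$ as $y\to0$. Hence $s^-<s^\free\le0<s^+$.

We state three lemmas, prove them in turn, and then deduce Theorem \ref{th.FE}.

\begin{lemma}\label{l.poly}
In {\rm(P)}, the expansion \eqref{e.FE} holds with $s=s^\xi$ and $\mathcal E(L)=O(e^{-cL})$, for some constants $\nu$ and $\Gamma$.
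\end{lemma}

In particular, $b$ is the positive constant of \cite[Proposition 2.2]{CGN2}.

For the next lemma, $A$ is one of the following: $A=\Omega=\D$ with boundary condition $\xi$; a window as in (W) or (W$'$); or $A=\Omega=\hat\C$. There are thus four \emph{boundary types}: $+$, $-$, free and window. Let $g=e^{2u}|dz|^2$ be a metric which is smooth on $\bar A$. Denote its curvature by $K$, the geodesic curvature of $\p A$ by $k$, arc length by $d\ell$, and the outward unit normal derivative by $\p_n$. Put
\[
f_L=(Le^u)^{15/8}1_A,\qquad W(A,L^2g)=W(f_L).
\]
By \eqref{e.dW}, the left side of the next formula is the derivative of $W(A,L^2e^{2\lambda\omega}g)$ at $\lambda=0$.

\begin{lemma}\label{l.anomaly}
There are a universal constant $\mathsf c$, and constants $s,s'$ depending only on the boundary type, such that for every smooth $\omega$ on $\bar A$ and every $\eps>0$,
\begin{multline}\label{e.anomaly}
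\frac{15}8\int\mu_{f_L}f_L\,\omega=2bL^2\int_A\omega\,d\vol+sL\int_{\p A}\omega\,d\ell+s'\int_{\p A}\p_n\omega\,d\ell\\
-\frac{\mathsf c}{12\pi}\Bigl(\int_AK\omega\,d\vol+\int_{\p A}k\omega\,d\ell\Bigr)+O(L^{-1+\eps}).
\end{multline}
For type $\xi$ we have $s=s^\xi$. The error is uniform over $C^\infty$-compact families of $(A,g,\omega)$. If $A=\Omega$, it suffices that the field agree with $f_L$ in a fixed neighborhood of the support of $\omega$.
\end{lemma}

\begin{lemma}\label{l.c}
$\mathsf c=1/2$.
\end{lemma}

\subsection{Polygons}

\pf{Lemma \ref{l.poly}}
By scaling and \eqref{e.dW}, $L\p_L\log\E[e^{tm}]=\frac{15}8\int_{L\Omega}\mu_{L\Omega,1}$. Let $d(z)$ and $r(z)$ be the distances from $z$ to the boundary and to the vertices of $L\Omega$. Put $E(z)=\mu_{L\Omega,1}(z)-M^\xi(d(z))$, and fix a small $\delta=\delta(\Omega)>0$. Then
\begin{equation}\label{e.E}
|E(z)|\le C\,d(z)^{-1/8}e^{-c\,r(z)}.
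\end{equation}
If $d(z)\le\delta r(z)$, this follows from Proposition \ref{pr.loc} for the half-disk of radius $3\delta r(z)$ at the nearest boundary point. Otherwise use the disk $B(z,d(z)/2)$ and compare both terms with $M$.

The sector of radius $2\delta L$ at the $j$th vertex is the image of a patch, given by $z\mapsto z^{\alpha_j}$. Proposition \ref{pr.loc} compares $L\Omega$ with this sector, and compares the sector with any larger one. So within distance $\delta L$ of the vertex, $E=E_j+O(d^{-1/8}e^{-cL})$, where $E_j$ is a function on the infinite wedge which is independent of $L$ and satisfies \eqref{e.E}. Therefore $\int E=\sum_j\int E_j+O(e^{-cL})$.

For $y\le\delta L$, the level line $\{d=y\}$ has length $L|\p\Omega|-c_\Omega y$, with $c_\Omega$ depending only on the angles. By the coarea formula,
\[
\frac{15}8\int_{L\Omega}M^\xi(d(z))\,d^2z=2b|\Omega|L^2+s^\xi|\p\Omega|L+\mathrm{const}+O(e^{-cL}).
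\]
Add $\frac{15}8\int E$ and integrate against $dL/L$. \qed

\subsection{The conformal anomaly}

\pf{Lemma \ref{l.anomaly}}
Put $T=(\log L)^2$, and write $O^*$ for bounds up to a power of $T$. Fix $\eps\in(0,1)$ and an integer $N$ which is large in terms of $\eps$.

\medskip\noindent\emph{Step 1: charts along the boundary.}
Parametrize $\p A$ by $g$-arc length $q$, with $A$ on the left. For a window, let $\phi_q(z)$ be the Taylor polynomial of degree $N$ of this parametrization at $q$, evaluated at $q+z/L$. For $A=\Omega=\D$, write the parametrization as $e^{i\vartheta(q)}$ and take the Taylor polynomial of $\vartheta$ instead, so that $\phi_q$ maps the real axis into $\p\D$.

Write $z=x+iy$ and $\kappa=k(q)/L$. In this chart the metric $L^2g$ has the form $e^{2U(z/L)}|dz|^2$, where $U$ is smooth, $U(0)=\p_xU(0)=0$ and $\p_yU(0)=-k(q)$. Thus for $|z|\le cL$,
\begin{equation}\label{e.chart}
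\phi_q^*f_L=\bigl(e^{-15\kappa y/8}+O(|z|^2/L^2)\bigr)1_{\phi_q^{-1}(A)},
\end{equation}
and the boundary of $\phi_q^{-1}(A)$ is within $O(|z|^{N+1}/L^N)$ of the real axis.

Call $\{\phi_q(iy):0<y\le T\}$ the \emph{collar}. Since $\p_q\phi_q(z)=L\phi_q'(z)+O(|z/L|^N)$, the pair $(q,y)$ is a coordinate system on it, with Euclidean area element $L|\phi_q'(iy)|^2(1+O^*(L^{-N}))\,dq\,dy$.

We claim that for $0<y\le T$,
\begin{equation}\label{e.collar}
\phi_q^*\mu_{f_L}(iy)=n_0(y)+\kappa\,n_1(y)+O^*(y^{-1/8}L^{-2+\eps}),
\end{equation}
where $n_0,n_1=O^*(y^{-1/8})$ depend only on $y$, $L$, $\eps$ and the boundary type.

\medskip\noindent\emph{Step 2: proof of \eqref{e.collar}.}
For type $\xi$, Proposition \ref{pr.loc} lets us replace $\Omega$ by the half-disk of radius $4T$, at a cost $O(y^{-1/8}e^{-cT})$. There the field is $1-\frac{15}8\kappa\im z+O^*(L^{-2})$. Now \eqref{e.lip} and Lemma \ref{l.taylor} give \eqref{e.collar}.

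For a window, apply Proposition \ref{pr.window} with $R=L^{1-\eps/2}$. At a cost $O^*(L^{-2+\eps})$, we may work in $V$ with $+$ boundary conditions. For large $N$, \eqref{e.lip} lets us replace $\phi_q^{-1}(A)$ by $\HH$ in \eqref{e.chart}, at a cost $O(L^{-2})$.

By GHS, the rescaled covariance of the spins at $iy$ and $w$, for any nonnegative field in $V$, is at most its zero-field value in the half-plane $\{\im z<3T\}$ with $+$ boundary conditions. By \eqref{e.CHI}, this value is $G_1(iy)G_1(w)(\sqrt{\cosh(\mathsf g/2)}-1)$, with $G_1$ and $\mathsf g$ taken in that half-plane. It is $O(T^4|w|^{-4})$ when $0<\im w<3T$ and $|w|\ge10T$. So we may drop the term $O(|z|^2/L^2)$ in \eqref{e.chart} at a cost $O^*(L^{-2})$.

We are left with the field $e^{-15\kappa\im z/8}1_\HH$ in $V$. It has nonnegative real part for complex $|\kappa|\le1/(6T)$. By the Lee--Yang theorem \cite{LY}, the lattice magnetization at $iy$ is analytic in this disk and has nonnegative real part. (A negative real part would produce a zero of the partition function after adding a field of positive real part at that site.) At $\kappa=0$ the magnetization is bounded, by comparison with a unit disk. Carath\'eodory's inequality bounds its $n$th Taylor coefficient by $C(6T)^n$, uniformly in $a$. This gives \eqref{e.collar}.

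\medskip\noindent\emph{Step 3: the bulk.}
At a point $w\in A$ outside the collar, a cubic change of coordinate removes the harmonic part of the second-order Taylor polynomial of $u$. This gives a patch $\phi$ of radius $T/2$, centered at $w$, in which
\[
\phi^*f_L=1-\tfrac{15}{32}K(w)L^{-2}|z|^2+O^*(L^{-3}).
\]
By Proposition \ref{pr.loc}, \eqref{e.lip} and Lemma \ref{l.taylor},
\begin{equation}\label{e.bulk}
\tfrac{15}8\,\mu_{f_L}f_L\,d^2w=\bigl(c_1(L)L^2+c_3(L)K(w)+O^*(L^{-1})\bigr)\,d\vol,
\end{equation}
where $c_1(L)=2b+O(e^{-cT})$ and $c_3(L)=O^*(1)$ depend only on $L$.

\medskip\noindent\emph{Step 4: summation.}
Integrate $\omega$ against the right side of \eqref{e.bulk} over all of $A$. By Step 1 and \eqref{e.collar}, the correction from the collar is, up to $O^*(L^{-1+\eps})$,
\[
L\int dq\int_0^T\Bigl(\tfrac{15}8(n_0+\kappa n_1)e^{-15\kappa y/8}-c_1(L)e^{-2\kappa y}\Bigr)\Bigl(\omega(q)-\frac yL\,\p_n\omega(q)\Bigr)dy.
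\]
Expanding to first order in $1/L$, we find that the left side of \eqref{e.anomaly} equals
\[
c_1L^2\!\int\omega\,d\vol+c_2L\!\int\omega\,d\ell+c_3\!\int K\omega\,d\vol+c_4\!\int k\omega\,d\ell+c_5\!\int\p_n\omega\,d\ell+O^*(L^{-1+\eps}).
\]
The coefficients $c_i=c_i(L)$ do not depend on $(A,g,\omega)$, except through the boundary type. For type $\xi$, we have $c_2(L)=\int_0^T(\frac{15}8n_0-c_1)\,dy\to s^\xi$.

For $\lambda\in[1,2]$, the pairs $(\lambda L,g)$ and $(L,\lambda^2g)$ define the same field. Take $g$ on a disk with $K$ and $k$ nonconstant, so that the five functionals of $\omega$ above are linearly independent. Comparing the two expansions gives
\[
c_i(\lambda L)-c_i(L)=O^*(L^{-1+\eps-d_i}),\qquad (d_1,\dots,d_5)=(2,1,0,0,0).
\]
Summing over dyadic scales shows that each $c_i(L)$ converges at this rate, and so can be replaced by its limit. By uniqueness of the expansion, the limits do not depend on $\eps$.

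\medskip\noindent\emph{Step 5: $c_3=c_4$.}
This is the Wess--Zumino consistency condition. Replacing $g$ by $e^{2\omega}g$ adds $-\Delta\omega\,d\vol$ to $K\,d\vol$ and $\p_n\omega\,d\ell$ to $k\,d\ell$. Integrate the variation of $W$ around the boundary of the square of metrics $e^{2(\lambda_1\omega_1+\lambda_2\omega_2)}g$, $\lambda_i\in[0,1]$. The terms with $c_1,c_2,c_5$ are variations of the area, of the length and of $\int k\,d\ell$, so they contribute zero. Green's formula and the limit $L\to\infty$ leave
\[
(c_4-c_3)\int_{\p A}(\omega_2\p_n\omega_1-\omega_1\p_n\omega_2)\,d\ell=0.
\]
Hence $c_4=c_3$. Set $\mathsf c=-12\pi c_3$, $s=c_2$ and $s'=c_5$.

All estimates involve finitely many derivatives of the data. When $A=\Omega$, they use the field only in patches near the support of $\omega$. This gives the last assertions of the lemma. \qed

\subsection{The central charge}

\pf{Lemma \ref{l.c}}
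We first derive a Ward identity. Take $\Omega=\HH$ and $\xi=+$, and let $f\ge0$ vanish near $0$. Let $\psi_\lambda$ be the flow of the vector field $1/w-w/r$, where $r>0$, and define $f^\lambda$ by $\psi_\lambda^*f^\lambda=f$. We claim that as $y\to0$,
\begin{equation}\label{e.ward}
\mu_f(iy)=G_1(iy)\bigl(1+\tau y^2+o(y^2)\bigr),\qquad\text{where }\tau=\p_\lambda W(f^\lambda)\big|_{\lambda=0}.
\end{equation}

Put $\mathsf p(w)=\im w/|w|^2$, and let $\mathbf E$ be the average over $e\in\{\pm1\}^n$ with the weights in \eqref{e.CHI}. Since $\mathsf g(iy,w)=2y\,\mathsf p(w)+O(y^3)$,
\[
\frac{G_{n+1}(iy,w_1,\dots,w_n)}{G_1(iy)\,G_n(w_1,\dots,w_n)}
=\Bigl(\mathbf E\cosh\Bigl(\frac12\sum_je_j\mathsf g(iy,w_j)\Bigr)\Bigr)^{1/2}
=1+\frac{y^2}4\mathbf E\Bigl(\sum_je_j\mathsf p(w_j)\Bigr)^2+o(y^2).
\]
On the other hand, the series for $e^{W(f^\lambda)}$ is that for $e^{W(f)}$ with $G_n$ replaced by
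\[
\prod_j|\psi_\lambda'(w_j)|^{1/8}\,G_n(\psi_\lambda w_1,\dots,\psi_\lambda w_n).
\]
At $\lambda=0$, direct differentiation gives
\[
\p_\lambda\,\mathsf g(\psi_\lambda w,\psi_\lambda w')=-2\mathsf p(w)\mathsf p(w'),\qquad
\p_\lambda\log\frac{|\psi_\lambda'(w)|}{\im\psi_\lambda(w)}=2\mathsf p(w)^2.
\]
So the logarithmic derivative of the transported $G_n$ is also $\frac14\mathbf E(\sum_je_j\mathsf p(w_j))^2$. On the support of $f$, both difference quotients are at most $C^nG_n$. Since \eqref{e.series} converges for $Cf$, dominated convergence gives \eqref{e.ward}.

For $r\in\{1,2\}$, the map $\zeta=-\frac r2\log(1-w^2/r)$ sends $\HH$ onto the slit strip
\[
\Sigma_r=\{|\im\zeta|<\pi r/2\}\setminus[0,\infty),
\]
and turns $\psi_\lambda$ into translation by $\lambda$. Write $x=\re\zeta$. Choose a smooth function $u(x)$ which vanishes on $[-1,1]$, with $u'=1/r$ near $-\infty$ and $u'=-2/r$ near $+\infty$. Near each of the three ends, the metric $e^{2u}|d\zeta|^2$ is Euclidean in a multiple of the coordinate $e^{\zeta/r}$ or $e^{-2\zeta/r}$, which opens that end into a half-disk. Transported to $\bar\D$, the metric is therefore smooth except at the tip of the slit, and $\omega=u'$ is smooth and vanishes near the tip.

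Fix a smooth cutoff $\eta(\zeta)\in[0,1]$, equal to $0$ for $|\zeta|\le1/4$ and to $1$ for $|\zeta|\ge1/2$. Take the field $f=\eta\,(Le^u)^{15/8}$ in $\Sigma_r$, and let $\tau_r$ be the corresponding coefficient in \eqref{e.ward}. We compute $\tau_1-\tau_2$ in two ways as $L\to\infty$. Both use the patch $\zeta=z^2/2$ of radius $\sqrt2$. In this patch the field does not depend on $r$, and Proposition \ref{pr.loc} applies with $\rho=3/4$ and $h\asymp L^{15/8}$.

First, by \eqref{e.ward} and \eqref{e.dW},
\[
\tau_r=-\int\mu_f\,\p_xf=-L^{15/8}\int\mu_f\,\p_x\eta-\frac{15}8\int\mu_ff\,\omega.
\]
By \eqref{e.loc}, the first term on the right is the same for $r=1$ and $r=2$, up to $o(1)$. We apply Lemma \ref{l.anomaly} to the second. Here $k=0$ and $\p_n\omega=0$. The left end has width $\pi r$ and two sides, and the right ends have total width $\pi r$ and four sides. Hence
\[
\int\omega\,d\vol=0,\qquad\int\omega\,d\ell=-2,\qquad
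-\int K\omega\,d\vol=\pi r\int_\R u''u'\,dx=\frac{3\pi}{2r}.
\]
Thus $\frac{15}8\int\mu_ff\omega=-2s^+L+\mathsf c/(8r)+o(1)$, and $\tau_1-\tau_2=-\mathsf c/16+o(1)$.

Second, the patch coordinate is $z=\sqrt{2\zeta}=w+w^3/(4r)+O(w^5)$, and it preserves the imaginary axis. At $w=iy$ we have
\[
\im z=y\Bigl(1-\frac{y^2}{4r}+O(y^4)\Bigr),\qquad\Bigl|\frac{dz}{dw}\Bigr|=1-\frac{3y^2}{4r}+O(y^4).
\]
So in the coordinate $z$, the magnetization has the expansion \eqref{e.ward} with coefficient $\tau_r+1/(16r)$. By the last assertion of Proposition \ref{pr.loc}, these coefficients for $r=1$ and $r=2$ differ by $O(e^{-cL})$. Therefore $\tau_1-\tau_2=-1/32+o(1)$, and $\mathsf c=1/2$. \qed

\subsection{The logarithmic and constant terms}

\pf{Theorem \ref{th.FE}}
Take $\omega=1$ in \eqref{e.anomaly}, use the Gauss--Bonnet formula, and integrate against $dL/L$. This gives
\begin{equation}\label{e.expg}
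W(A,L^2g)=b\,\vol(A)L^2+s\,\ell(\p A)L-\frac{\chi(A)}{12}\log L+\Gamma(A,g)+O(L^{-1+\eps})
\end{equation}
for a constant $\Gamma(A,g)$. Integrating \eqref{e.anomaly} along the metrics $e^{2\lambda\omega}g$, $0\le\lambda\le1$, gives
\begin{equation}\label{e.PA}
\Gamma(A,e^{2\omega}g)-\Gamma(A,g)=-\frac1{48\pi}\Bigl(\int_A(|\nabla\omega|^2+2K\omega)\,d\vol+2\int_{\p A}k\omega\,d\ell\Bigr)+s'\int_{\p A}\p_n\omega\,d\ell.
\end{equation}
With the Euclidean metric, \eqref{e.expg} is \eqref{e.FE} in (W) and (W$'$). We treat the remaining assertions in turn.

\medskip\noindent\emph{Smooth domains.}
The map $F:\D\to\Omega$ is smooth up to the boundary, with nonvanishing derivative. Apply \eqref{e.expg} to $|F'|^2|dz|^2$ on $\D$, and \eqref{e.PA} to the Euclidean metric and the harmonic function $\omega=\log|F'|$. This gives \eqref{e.FE} with $\Gamma=\gamma^\xi-\mathcal I(\Omega)$.

\medskip\noindent\emph{Polygons.}
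Let $w_j$ be the vertices. Choose smooth functions $\eta_j$ on $(0,\infty)$, depending only on $\alpha_j$, with $\eta_j(r)=(1/\alpha_j-1)\log r$ for $r\le1/4$ and $\eta_j(r)=0$ for $r\ge1/2$. For small $\delta$, consider on $\Omega$ the metric
\[
\exp\Bigl(2\sum_j\eta_j(|w-w_j|/\delta)\Bigr)|dw|^2.
\]
Near $w_j$ it is a multiple of $|d(w-w_j)^{1/\alpha_j}|^2$. So its pullback $g_\delta=e^{2u_\delta}|dz|^2$ under $F$ is smooth on $\bar\D$, and $\p\D$ is a geodesic for it.

Apply \eqref{e.surgery} in the sector of radius $\delta$ at each vertex. Up to $o(1)$, the difference $\log\E[e^{tm}]-W(\D,L^2g_\delta)$ depends only on $L$, $\delta$, $\xi$ and the angles. Write $\equiv$ for equality up to a term depending only on $\delta$, $\xi$ and the angles. Comparing Lemma \ref{l.poly} with \eqref{e.expg}, and using \eqref{e.PA} with $\int\p_nu_\delta=-2\pi$, we get
\begin{equation}\label{e.Gpoly}
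\Gamma\equiv-\frac1{48\pi}\Bigl(\int_\D|\nabla u_\delta|^2+2\int_{\p\D}u_\delta\Bigr).
\end{equation}

We evaluate this as $\delta\to0$. Put $\beta_j=\alpha_j-1$, $\lambda=\log|F'(0)|$ and $\lambda_j=\sum_{k\ne j}\beta_k\log|z_j-z_k|$. By the Schwarz--Christoffel formula,
\[
\log|F'(z)|=\lambda+\sum_j\beta_j\log|z-z_j|,\qquad\sum_j\beta_j=-2.
\]
Hence $\int_{\p\D}u_\delta\to2\pi\lambda$. The preimage of the $j$th sector is asymptotically a half-disk of radius $r_j$, where $\alpha_j\log r_j=\log(\alpha_j\delta)-\lambda-\lambda_j$, with errors that are powers of $\delta$. By scale invariance, the Dirichlet energy of $u_\delta$ in it tends to a constant depending only on $\alpha_j$.

Outside these sets, apply Green's formula to $\log|F'|-\lambda$. On the unit circle this function has mean zero and normal derivative $-1$, so only the small arcs contribute. The energy there is $-\pi\sum_j\beta_j(\beta_j\log r_j+\lambda_j)+o(1)$. Substituting in \eqref{e.Gpoly},
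\[
\Gamma\equiv-\frac1{48}\Bigl(4+\sum_j\frac{\beta_j^2}{\alpha_j}\Bigr)\lambda+\frac1{48}\sum_j\frac{\beta_j}{\alpha_j}\lambda_j+o(1).
\]
Subtract the formulas for two polygons with the same angles, and let $\delta\to0$. Since $4+\sum_j\beta_j^2/\alpha_j=\sum_j(1/\alpha_j-\alpha_j)$, we obtain the stated expression for $\Gamma$. Finally, dilating $\Omega$ by $r$ amounts to replacing $L$ by $rL$ in Lemma \ref{l.poly}, which changes $\Gamma$ by $-\nu\log r$. This identifies $\nu$.

\medskip\noindent\emph{Windows in the plane.}
We may assume that $\p A$ is analytic. Indeed, $\p A$ is a $C^\infty$ limit of level lines of the maps defining the $\mathcal I(U_j)$. Along this approximation the $\mathcal I(U_j)$ converge. So does $\Gamma$, because $W$ converges for fixed $L$ and the error in \eqref{e.expg} is uniform.

Let $U=F(\D)$ be a bounded component of $\C\setminus\bar A$. Then $F$ extends to a patch of radius larger than $1$. Choose a smooth conformal metric $\tilde g$ on $\hat\C$ which equals $|F'|^2|dz|^2$ near $\bar\D$. By \eqref{e.surgery}, applied to both sides,
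\[
W(A,L^2|dz|^2)-W(A\cup\bar U,L^2|dz|^2)=W(\D^*,L^2\tilde g)-W(\hat\C,L^2\tilde g)+o(1).
\]
Here $\D^*$ is a window after a M\"obius map. Apply \eqref{e.PA} to both terms on the right, with a fixed reference metric which is Euclidean near $\bar\D$. The integrals over $\D^*$ cancel, the boundary of $\D^*$ has $k=-1$, and the $s'$ term vanishes because $\log|F'|$ is harmonic. The constant term on the right is thus $\gamma_1+\mathcal I(U)$, with $\gamma_1$ universal. Filling the holes one at a time reduces the problem to simply connected $A$.

Let then $F$ map $\D^*$ onto the outside of $A$. By scaling we may assume $|F'(\infty)|=1$, so that $h=\log|F'|=O(|z|^{-2})$. Choose a smooth metric $g=e^{2u}|dz|^2$ on $\hat\C$ with $u=0$ near $\bar A$. Choose another one, $\tilde g=e^{2\tilde u}|dz|^2$, with $\tilde u=u\circ F+h$ near the closure of $\D^*$. Filling the outside by \eqref{e.surgery} gives
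\begin{equation}\label{e.outer}
\Gamma(A,g)-\Gamma(\hat\C,g)=\Gamma(\D,\tilde g)-\Gamma(\hat\C,\tilde g),
\end{equation}
where $\D$ is now a window. Both $h$ and $\p_nh$ have mean zero on the unit circle, so \eqref{e.PA} gives
\[
\Gamma(\D,\tilde g)=\gamma_0-\frac1{48\pi}\int_\D|\nabla\tilde u|^2.
\]
Since $\tilde u-u$ vanishes at infinity, \eqref{e.PA} and an integration by parts give
\[
48\pi\bigl(\Gamma(\hat\C,g)-\Gamma(\hat\C,\tilde g)\bigr)=\lim_{R\to\infty}\int_{B(0,R)}\bigl(|\nabla\tilde u|^2-|\nabla u|^2\bigr)
=\int_\D|\nabla\tilde u|^2+\int_{\D^*}|\nabla h|^2.
\]
In the last step, the energies of $u\circ F$ and $u$ cancel by conformal invariance. The cross term vanishes because $h$ is harmonic and $u\circ F=0$ on the unit circle. Now \eqref{e.outer} yields
\[
\Gamma=\gamma_0+\frac1{48\pi}\int_{\D^*}\Bigl|\frac{F''}{F'}\Bigr|^2=\gamma_0+\mathcal I(\C\setminus\bar A),
\]
which completes the proof. \qed

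\end{document}
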